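\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bV}{\mathbf V}
\newcommand{\sV}{\mathsf V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\one}{\mathbf 1}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tl}{\widetilde}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

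\title{Vertex algebras associated with Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every connected reductive group $G$ and every finite-dimensional representation $N$, we construct a simple conformal vertex superalgebra whose associated variety is the Coulomb branch of Braverman, Finkelberg and Nakajima. We show that it is finitely strongly generated and quasi-lisse. It is the kernel of screening operators on the tensor product of the chiral universal centralizer with free fermions, and the screening operators come from the flat sections of monodromy-free opers. The varieties obtained include the affine hypertoric varieties and all slices in affine Grassmannians of type ADE.
\end{abstract}

\section{Introduction}

Coulomb branches are affine Poisson varieties $\mathcal M_C(G,N)$ attached to a connected reductive group $G$ and a representation $N$. They were defined by A.~Braverman, M.~Finkelberg and H.~Nakajima through a convolution product on equivariant homology \cite{BFN1}, and they have symplectic singularities \cite{Be}. Tori give the affine hypertoric varieties. Quivers of type ADE give the slices in affine Grassmannians and their generalizations \cite{BFN2}. For general $G$, no presentation as a Hamiltonian reduction of a vector space is available, and there need not be a symplectic resolution.

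A vertex algebra $V$ determines a Poisson variety $X_V$, its associated variety \cite{A1}, and a basic problem is to realize a given symplectic singularity in this way. The main method has been BRST reduction. It was applied to Slodowy varieties in \cite{AKM} and to hypertoric varieties by T.~Kuwabara \cite{Ku}, whose algebras live over the universal Poisson deformation. T.~Arakawa, A.~Ferrari and S.~M\"oller added fermions and obtained the unimodular hypertoric varieties themselves \cite{AFM}. For non-abelian reductions, see \cite{AKMo,CSYZ,ADS}. On the Coulomb side, the boundary vertex algebras of B-twisted gauge theories \cite{CG} are expected to be chiral quantizations of $\mathcal M_C(G,N)$; see the introduction of \cite{AFM}. The difficulty is to include the monopole operators. This was done for tori in \cite{BCDN}, and a conjectural description for Nahm pole boundary conditions is given in \cite{O}. As far as we know, the other Coulomb branches realized so far are special ones with a second description. Examples are the universal centralizer, which is the case $N=0$, and the Moore--Tachikawa varieties of type A \cite{A4}.

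In this paper, we solve the problem for all pairs $(G,N)$. We construct a simple conformal vertex superalgebra $\sV(G,N)$, prove that it is finitely strongly generated, and obtain an isomorphism of graded Poisson varieties
\[
X_{\sV(G,N)}\simeq \mathcal M_C(G,N)
\]
(Theorem~\ref{main}). No assumption is made on $G$ or $N$. We do not compare $\sV(G,N)$ with the boundary algebras of physics.

The construction starts from chiral differential operators on the Langlands dual group at the critical level. By results of E.~Frenkel and D.~Gaitsgory \cite{FG2,FG3}, the Feigin--Frenkel center acts on them through monodromy-free $G$-opers. Pairing the flat sections in $N$ with free fermions gives screening operators, and we take their kernel. For $G=\C^\times$ and $N=\C$ this is the bosonization of \cite{FMS}; screening kernels for tori appear in \cite{BCDN,BF}. The classical model is the embedding of the Coulomb branch algebra into functions on the universal centralizer \cite{BFN1,T}. We also borrow the use of irregular opers from \cite{FFR} and a holonomicity argument from \cite{ES}.

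The paper is arranged as follows. Sections~\ref{s:pre} and~\ref{s:C} fix notation and characterize the Coulomb branch algebra by a divisibility condition. Section~\ref{s:D} treats the critical level. In Section~\ref{s:V} we define the vertex algebras and construct their conformal vectors. Section~\ref{s:fg} proves finite generation, and Section~\ref{s:X} determines the associated variety. Simplicity and the main theorem are in Section~\ref{s:main}.

\section{Preliminaries}\label{s:pre}

Vertex algebras are superalgebras over $\C$. We put $C_2(V)=V_{(-2)}V$ and $R_V=V/C_2(V)$. The associated variety $X_V$ is the reduced spectrum of $R_V$, so its points are the characters of $R_V$. As usual, $V$ is called \emph{finitely strongly generated} if $R_V$ is finitely generated. It is \emph{quasi-lisse} if in addition $X_V$ has finitely many symplectic leaves.

Li's filtration $F^pV$ is spanned by the vectors $a^1_{(-n_1-1)}\cdots a^k_{(-n_k-1)}\one$ with $n_i\ge0$ and $\sum n_i\ge p$. We have $F^1V=C_2(V)$ and $a_{(n)}F^pV\subset F^{p-n-1}V$, and $\gr V$ is generated by $R_V$ as a differential algebra \cite{Li}.

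Weights lie in $\frac12\mathbb Z$ and need not be bounded below. An operator has \emph{degree} $k$ if it raises weights by $k$. For a graded space $M$, let $M'$ be its graded dual and $\widehat M$ the product of its weight spaces. A functional $\phi$ on $V$ is \emph{smooth} if, for each $a$, we have $\phi\circ a_{(-n)}=0$ for $n\gg0$. Smoothness is preserved by tensor products and by composition with modes.

Let $G$ have rank $r$, maximal torus $T$, Weyl group $W$ and positive unipotent subgroup $U$. Let $\check\rho$ be the half-sum of the positive coroots. Let $H$ be the Langlands dual group, with maximal torus $\check T$, so that $\ft\subset\fh^*$. A dominant coweight $\lambda$ of $G$ gives an irreducible $H$-module $V_\lambda$, and we put $E_\lambda=V_\lambda\otimes V_\lambda^*\subset\C[H]$. Fix a basis $e_1,\dots,e_d$ of $N$ with weights $\epsilon_1,\dots,\epsilon_d$, and set
\[
\ell(\lambda)=\sum_a\max(-\epsilon_a(\lambda),0),\qquad
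\mathbf e_\lambda=\prod_a\epsilon_a^{\max(-\epsilon_a(\lambda),0)}\in\C[\ft].
\]

We also use $\tl G=G\times\C^\times$, where $\C^\times$ acts on $N$ by scalars. Objects attached to $\tl G$ carry a tilde. We write $m$ for the coordinate on $\operatorname{Lie}\C^\times$, and call the $\C^\times$-component of a coweight its \emph{charge}.

\section{Coulomb branches}\label{s:C}

Let $\cA(G,N)=\C[\mathcal M_C(G,N)]$, graded by half the homological degree. Let $\cS\subset\fh^*$ be the Kostant slice, and let
\[
\cZ=\{(h,x)\in H\times\cS\mid \operatorname{Ad}^*_hx=x\}\subset T^*H
\]
be the universal centralizer. We recall the following from \cite{BFM} and \cite[Sections 3, 5, 6]{BFN1}.
\begin{itemize}
\item[(C1)] There are embeddings of graded Poisson algebras
\[
\cA(G,N)\subset\cA(G,0)=\C[\cZ]\subset\C[\ft^{\reg}\times\check T]^W .
\]
We expand elements as $f=\sum_\mu f_\mu t^\mu$ with $f_\mu\in\C[\ft^{\reg}]$.
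\item[(C2)] Put $\mathbf a_\lambda=\prod_{\alpha>0}\alpha^{\alpha(\lambda)}$. If $f\in\cA(G,N)$ and $\lambda$ is a maximal dominant exponent of $f$, then $f_\lambda\in\C[\ft]^{W_\lambda}\mathbf e_\lambda/\mathbf a_\lambda$. Each element of this space equals $f_\lambda$ for some $f\in\cA(G,N)$ whose exponents are weights of $V_\lambda$.
\item[(C3)] For $f\in\cA(G,N)$, each $f_\mu$ is divisible by $\mathbf e_\mu$ in $\C[\ft^{\reg}]$.
\item[(C4)] The part $\cA(\tl G,N)^0$ of charge zero satisfies $\cA(\tl G,N)^0/(m)=\cA(G,N)$, compatibly with (C1).
\end{itemize}

\begin{lemma}\label{crit}
Let $P\subset\cA(\tl G,0)$ be a subspace whose elements satisfy the divisibility in {\rm(C3)}. Suppose that, for every dominant $\lambda$ and every $p\in\C[\tl\ft]^{W_\lambda}$, some $f\in P$ has $f_\lambda=p\,\mathbf e_\lambda/\mathbf a_\lambda$ and has only weights of $V_\lambda$ as exponents. Then $P=\cA(\tl G,N)$. The same holds for the parts of charge zero.
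\end{lemma}
\begin{proof}
Let $f\in\cA(\tl G,0)$ satisfy the divisibility, and let $\lambda$ be a maximal dominant exponent. The weights $\epsilon_a+m$ of $\tl G$ are prime to the roots, so the polynomial $\mathbf a_\lambda f_\lambda$ is divisible by $\mathbf e_\lambda$. We can therefore remove this term by subtracting an element of $P$. By induction, $P$ consists of all such $f$. By (C2) and (C3), the same argument applies to $\cA(\tl G,N)$.
\end{proof}

\begin{lemma}\label{top}
For $p\in\C[\ft]^{W_\lambda}$, some $f\in\C[\ft]^WE_\lambda|_{\cZ}$ has $f_\lambda=p/\mathbf a_\lambda$.
\end{lemma}
\begin{proof}
By \cite{YZ}, the matrix coefficients of $V_\lambda$ span the image of the intersection pairing $IH_T^*(\overline{Gr}{}^\lambda)^{\otimes2}\to H^T_*(\overline{Gr}{}^\lambda)$. The restriction $IH_T^*(\overline{Gr}{}^\lambda)\to H_T^*(Gr^\lambda)$ is surjective by parity. Hence this image maps onto the Borel--Moore homology of the open orbit. Now take $W$-invariants.
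\end{proof}

\section{Chiral differential operators at the critical level}\label{s:D}

\subsection{Monodromy-free opers}
Let $\cD$ be the algebra of chiral differential operators on $H$ at the critical level \cite{AG,GMS}; on the center of $\fh$ this level is zero. It is induced from the functions $\C[JH]$ on the arc group, and $R_\cD=\C[T^*H]$. It has commuting left and right currents. Let $\fh^L_-$ and $\fh^R_-$ be the spans of their negative modes, and put $\fh_-=\fh_-^L\oplus\fh_-^R$.

The left and right Feigin--Frenkel centers are the same subalgebra $\fz\subset\cD$ \cite{FG1}. Let $(p_{-1},2\check\rho,p_1)$ be a principal triple in $\fg$, and let $q_i$ be a homogeneous basis of $\fg^{p_1}$. By \cite{FF}, $\fz$ has free generators $v_1,\dots,v_r$ which form the universal oper in canonical form,
\[
\nabla=\partial_w-\Phi(w),\qquad \Phi=p_{-1}+\sum_i v_iq_i .
\]
This identification respects coordinate changes and Poisson structures. The symbol of $v_i$ is the invariant polynomial $P_i$ with $P_i(\Phi)=v_i$. Let $Z$ be the polynomial ring in all modes of the $v_i$, and let $\nabla_\lambda$ be the canonical form of $\partial_w-p_{-1}-\lambda/w$. We use two theorems of Frenkel and Gaitsgory.
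\begin{itemize}
\item[(O1)] \cite{FG2} The ring $Z$ maps onto the endomorphism ring $\fz_\lambda$ of the Weyl module $\mathbb V_\lambda$. This is a polynomial ring with $r-\#\{\alpha>0\mid\alpha(\lambda+\check\rho)=k\}$ generators in each degree $k\ge1$. Its origin is $\nabla_\lambda$. Over $\fz_\lambda$, the oper has a fundamental solution in $U((w))\,w^\lambda\,G[[w]]$.
\item[(O2)] \cite{FG3} We have $\cD=\bigoplus_\lambda\cD_\lambda$, where $\ker(Z\to\fz_\lambda)$ acts locally nilpotently on $\cD_\lambda$. For finite-dimensional $E\subset\cD_\lambda$, the oper is trivial as a local system over $Z_E=Z/\operatorname{Ann}E$.
\end{itemize}
These are stated there for simple groups. The reductive case follows by adding Heisenberg factors, since the remaining central monodromy is locally constant and is trivial for $\nabla_\lambda$.

Let $Z_\lambda$ be the graded inverse limit of the $Z_E$ over graded $E\subset\cD_\lambda$. In any representation of $G$, the flat sections over $Z_E$ form a graded projective module, which is therefore graded free. Lifting bases, we get a homogeneous basis of flat sections with coefficients in $Z_\lambda$.

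\begin{lemma}\label{bar}
\begin{enumerate}
\item The space $\cD_\nu/\fh^L_-\cD_\nu$ is the left $V_\nu$-isotypic part of $\C[JH]$. The ring $Z_\nu$ acts on it through a polynomial ring $\bar Z_\nu$ with the generators described in {\rm(O1)}, now in degrees $-k$.
\item The graded dual of $\cD_\nu/\fh_-\cD_\nu$ is the free $\bar Z_\nu$-module on $E_\nu^*$.
\item There are unique $u_k\in\ft\otimes\bar Z_\nu$ of degree $-k$ such that $\nabla$ is the canonical form of
\[
\partial_w-p_{-1}-\frac\nu w-\sum_{k\ge1}u_kw^{-k-1}.
\]
They generate $\bar Z_\nu$. The modes of degree $-k$ are given by polynomials $M^\nu_k(u_1,\dots,u_k)$ whose linear part in $u_k$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\cD/\fh^L_-\cD=\C[JH]$, the modes of positive degree vanish, and those of degree zero act through the center of $U(\fh)$. This identifies the blocks with the isotypic parts. The module $\C[JH]$ is cofree over the positive right modes, with invariants $\C[H]$. So its contragredient is a sum of Weyl modules. Functionals killing $\fh_-^R$ are their singular vectors, and (1) and (2) follow from (O1).

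For (3), it suffices to prove the invertibility. A kernel vector would give a nonzero homogeneous infinitesimal $U$-gauge transformation whose effect lies in $\ft$. Its component along a highest occurring root $\beta$ is a multiple of $w^{-\beta(\check\rho)-k}$, and is killed by $\partial_w-\beta(\nu)/w$. This forces $\beta(\nu+\check\rho)+k=0$, which is impossible.
\end{proof}

In particular, the weight spaces of each $\cD_\nu$ are finite-dimensional.

\subsection{Isomonodromic vector fields}
The following fields generate the renormalized algebra of \cite{FG1}.

\begin{lemma}\label{theta}
There are $\Theta_i\in\cD_0$, of the same weight as $v_i$, with $v_{j(n)}\Theta_i\in\fz$ for $n\ge0$. Commutators with their modes of positive degree define derivations of $\bar Z_\nu$. An element killed by all these derivations of degree $\ge k_0$ lies in the subalgebra generated in degrees $>-k_0$.
\end{lemma}
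\begin{proof}
Deform the level to first order in a nondegenerate direction, with parameter $\varepsilon$. Lift $v_i$ to the left and right affine algebras, and put $\Theta_i=(v_i^L-v_i^R)/\varepsilon$. The commutator with a mode of $\Theta_i$ acts on $Z$ as the Hamiltonian vector field of the corresponding mode of $v_i$.

Nonnegative modes of left currents send $\Theta_i$ into the left affine algebra, whose modes of positive degree map $\cD$ into $\fh^L_-\cD$. So the modes of $\Theta_i$ of positive degree preserve $\fh^L_-\cD$, and we obtain derivations of $\bar Z_\nu$.

A homogeneous tangent vector to $\Spec\bar Z_\nu$ at the origin is a monodromy-free deformation. It thus has the form $\nabla_\nu\eta\in\fg^{p_1}[w^{\pm1}]$ with $\eta\in\fg[w^{\pm1}]$ homogeneous. By the definition of the Drinfeld--Sokolov bracket, it is the value of the Hamiltonian vector field of $\Res(\eta,\Phi)$, up to sign. Hence the derivations of degree $k$ span the corresponding part of the tangent space. For the last assertion, apply them to the variables of lowest degree on which the element depends.
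\end{proof}

\subsection{Three-point functions}
Let $\phi\in\cD_\nu'$, and let $E\subset\cD_\lambda$ and $E'\subset\cD_\mu$ be finite-dimensional graded subspaces. Define $\tau:Z_\nu\otimes Z_\lambda\otimes Z_\mu\to(E\otimes E')^*$ by
\[
\tau(g\otimes g'\otimes g'')(x,y)=\phi\bigl(g\,Y(g'x,1)g''y\bigr).
\]
Let $A=A(\phi,E,E')$ be the quotient by the largest ideal contained in $\ker\tau$. The three factors give Laurent series $\Phi$ over $A$ at $w=\infty,1,0$.

\begin{lemma}\label{three}
These series are the expansions of one element of $\fg\otimes A[w^{\pm1},(w-1)^{-1}]$, and $A$ is a quotient of $Z_\nu$. In any representation of $G$, every flat Laurent series at one of the three points is the expansion of a flat section with coefficients in $A[w^{\pm1},(w-1)^{-1}]$.
\end{lemma}
\begin{proof}
By the Borcherds identity, the three residues of $g(w)\Phi\,dw$ sum to zero for every $g\in\C[w^{\pm1},(w-1)^{-1}]$. So $\Phi$ is rational, and its coefficients at $0$ and $1$ are linear combinations of those at $\infty$.

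There is a fundamental solution at each point. At $\infty$ we use that $\phi$ kills operators of large degree. Gluing in the lattices spanned by these solutions gives a vector bundle on $\mathbb P^1_A$ with a regular connection. It is trivial on the geometric fibers, so it is pulled back from $\Spec A$. The connection is then the trivial one, because $\Omega^1_{\mathbb P^1}$ has no sections.
\end{proof}

\section{Screening operators}\label{s:V}

\subsection{The equivariant algebra}
Let $\cF$ be generated by odd fields with $b_a(z)c^{a'}(w)\sim\delta_{aa'}/(z-w)$. We regard $c$ as $N$-valued and $b$ as $N^*$-valued. Give $c^a$ weight $\epsilon_a(\check\rho)$ and $b_a$ weight $1-\epsilon_a(\check\rho)$. The weights of $\cF$ are bounded below, and its weight spaces are finite-dimensional. Put $B=\cD\otimes\cF$ and $B_\lambda=\cD_\lambda\otimes\cF$.

Let $s_1,\dots,s_d$ be a homogeneous basis of flat sections in $N$ over $Z_\lambda$, with dual basis $s_a^*$. On $B_\lambda$ define
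\[
S_a=\Res\,\langle b(w),s_a(w)\rangle,\qquad C_a=\Res\,w^{-1}\langle s_a^*(w),c(w)\rangle,\qquad \Pi=\prod_aS_aC_a .
\]
The $S_a$ and $C_a$ satisfy the Clifford relations, with $[S_a,C_{a'}]=\delta_{aa'}$. So $\Pi$ is a projector of degree zero onto the common kernel of the $S_a$. The same formulas make sense over any ring with a fundamental solution. For Laurent series at $\infty$ they act on $\widehat\cF$.

\begin{definition}
We put $\bV=\bV(G,N)=\bigoplus_\lambda\bV_\lambda$, where
\[
\bV_\lambda=\bigcap_a\ker S_a=\Pi B_\lambda=S_1\cdots S_dB_\lambda .
\]
\end{definition}

We write $\psi$ for the components of $b$ and of $\nabla c=\partial c-\Phi c$, and $\psi_-$ for the span of their negative modes.

\begin{proposition}
The space $\bV$ is a vertex subalgebra of $B$. It contains the currents and the fields $\psi$.
\end{proposition}
\begin{proof}
The $S_a$ kill $\one$ and commute with the currents. They also supercommute with the modes of $\psi$, because $[S_a,c(w)]=s_a(w)$.

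Let $x\in\bV\cap(E\otimes\cF)$ and $y\in\bV\cap(E'\otimes\cF)$ be homogeneous, and let $\phi\in\cD'_\nu$. By Lemma~\ref{three}, a flat section $s$ at $\infty$ is rational over $A(\phi,E,E')$. Its screening operators at the three points satisfy
\begin{equation}\label{ward}
S^\infty Y(f,1)f'=Y(S^1f,1)f'\pm Y(f,1)S^0f'\qquad(f,f'\in\cF).
\end{equation}
The operators $S^1$ and $S^0$ are $A$-linear combinations of the local $S_a$, which kill $x$ and $y$. Hence $\phi$ kills $S_aY(x,1)y$. Since $\phi$ is arbitrary, all $x_{(n)}y$ lie in $\bV$.
\end{proof}

\begin{proposition}\label{conf}
The algebra $\bV$ has a conformal vector which induces its grading and for which the currents are primary.
\end{proposition}
\begin{proof}
Take the conformal vector of $\cD$ for which the currents are primary of weight one \cite{GMS}. For $g\in\C[w^{\pm1}]$, its mode $L_g$ acts on $\Phi$ by the coordinate change
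\[
\Phi\mapsto(g\Phi)'+\eta_g'+[\eta_g,\Phi],\qquad \eta_g=g'\check\rho-\tfrac12g''p_1 .
\]
Let $K(x)$ be the bilinear current in $\cF$ with $[K(x)_{(n)},c(w)]=-w^nxc(w)$. Let $\omega_0$ be the conformal vector of $\cF$ giving $c$ weight zero. Then $\omega_0+\partial K(\check\rho)$ is conformal, and $K(p_1)$ is a primary of weight zero for it, with regular self-OPE. So $\omega_0+\partial K(\check\rho)+\frac12\partial^2K(p_1)$ is conformal as well. Its modes act by $c\mapsto gc'+\eta_gc$.

Let $\omega\in B$ be the sum of the two vectors. The commutator of its mode $L_g$ with the screening operator of $s$ is the screening operator of $[L_g,s]-gs'-\eta_gs$. This section is again flat. Thus every $L_g$ preserves $\bV$, and $\omega=L_{-2}\one\in\bV$.
\end{proof}

\subsection{Drinfeld--Sokolov reduction}
Let $H_{DS}$ be the principal Drinfeld--Sokolov reduction with respect to both the left and the right currents of $[\fh,\fh]$. It is exact on modules in the Kazhdan--Lusztig category \cite{A2}. The algebra $\mathbf I=H_{DS}(\cD)$ is the chiral universal centralizer. It is simple, and $R_{\mathbf I}=\C[\cZ]$ \cite{A4}.

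\begin{definition}
We put $\sV=\sV(G,N)=H_{DS}(\bV)\subset\mathbf I\otimes\cF$.
\end{definition}

The usual modification of the vector in Proposition~\ref{conf} makes $\sV$ conformal. Since its grading may be unbounded, we include a proof of the next lemma. The restriction in it is taken along the two moment maps, with the second slice chosen so that $T^*H|_{\cS\times\cS}=\cZ$.

\begin{lemma}\label{DS}
We have $R_\sV=R_\bV|_{\cS\times\cS}$.
\end{lemma}
\begin{proof}
For a module $M$, let $C(M)$ be the BRST complex. Let $\pi$ be its projection to the quotient by the following operators $g_{(-k)}$: all negative ghost modes, the current modes with $k\ge2$, and the modes with $k=1$ of the affine equations of the slices. By \cite{A2} and \cite[Theorem 7.1]{A3}, $\pi$ identifies $H_{DS}(M)/\mathcal W_{(-2)}H_{DS}(M)$ with this quotient, where $\mathcal W$ is the W-algebra. We must show that $\pi C_2(\bV)\subset\pi C_2(\sV)$; the other inclusion is clear.

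Let $M_1,M_2\subset\bV$ be finitely generated graded submodules. Let $Q_n$ be the span of $\pi(C(M_1)_{(-k)}C(M_2))$ for $k\ge n$. Modulo terms beginning with a negative mode of $g$, the Borcherds identity expresses $(g_{(-k)}x)_{(-n)}y$ and $x_{(-n)}g_{(-k)}y$ through the vectors
\[
x_{(-n-k-j)}g_{(j)}y,\qquad (g_{(j)}x)_{(-n-k-j)}y\qquad(j\ge0).
\]
This has two consequences. First, we can replace both factors by cocycles modulo $Q_{n+1}$, so $Q_n\subset\pi(\sV_{(-n)}\sV)+Q_{n+1}$. Second, by induction on the original weights, $Q_n$ is generated over $\C[\cS\times\cS]$ by the $\pi(x_{(-k)}y)$ with $k\ge n$ and with $x,y$ in fixed finite sets. So the lowest Drinfeld--Sokolov weight in $Q_n$ tends to infinity. Hence $Q_2\subset\pi C_2(\sV)$.
\end{proof}

\section{Finite generation}\label{s:fg}

\subsection{Fermions in a fixed background}
Consider an oper over $\C$ with rational flat sections and with poles only at $0,1,\infty$. Let $K^0,K^1\subset\cF$ and $K^\infty\subset\widehat\cF$ be the kernels of its screening operators. Let $K_\nu\subset\cF$ be the graded kernel for $\nabla_\nu$. We call $\lambda$ and $\mu$ \emph{aligned} if $\epsilon_a(\lambda)\epsilon_a(\mu)\ge0$ for all $a$. In that case $\ell(\lambda+\mu)=\ell(\lambda)+\ell(\mu)$.

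\begin{lemma}\label{ferm}
\begin{enumerate}
\item The span of $Y(K^1,1)K^0$ is dense in $K^\infty$.
\item There is a constant $C$, independent of $\nu$, such that $K_\nu$ vanishes in weights $<\ell(\nu)-C$ and equals $\psi_-K_\nu$ in weights $>\ell(\nu)+C$.
\item Let $\lambda,\mu$ be dominant and aligned, and take the canonical form of
\[
\partial_w-p_{-1}-\mu/w-\lambda/(w-1).
\]
Then, for each $n$,
\[
K^\infty\subset\widehat\cF_{>n}+\psi_-K^\infty+\sum_{i+j\le n}Y(K^1_{\le i},1)K^0_{\le j}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $0\ne f'\in K^0$. A functional in $\cF'$ which kills $Y(\cF,1)f'$ kills all $f_{(k)}f'$, by Taylor expansion. It is then zero, because $\cF$ is simple. So $Y(\cF,1)f'$ is dense in $\widehat\cF$. Now apply $S_1^\infty\cdots S_d^\infty$ and use \eqref{ward}.

We prove (2) and (3) together. Consider the gauge transformation from the displayed form to the canonical form. In a root space of height $j$, its logarithm has poles of order at most $j$ at $0$ and $1$, and is $O(w^{-j})$ at $\infty$. It is implemented by exponentials of modes of the currents $K(x)$. These intertwine $Y(\cdot,1)$. They preserve the filtration $\cF_{\le i}$ at $0$ and $1$, and they preserve $\widehat\cF_{>n}$ and the closure of $\psi_-$ at $\infty$. So we may use the displayed form, and likewise for $\nabla_\nu$.

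Replace $p_{-1}$ by $\varepsilon p_{-1}$. For $\varepsilon\ne0$ this is conjugation by an element of $T$. The flat sections are triangular, with entries given by iterated integrals of the polynomials $w^{\alpha(\mu)}(w-1)^{\alpha(\lambda)}$. Hence the projectors depend polynomially on $\varepsilon$ and preserve the filtrations. Their ranks are constant, and spanning a finite-dimensional space is an open condition. It therefore suffices to treat $\varepsilon=0$.

Now everything is graded by the fermion numbers of the $d$ pairs $(b_a,c^a)$ separately. We may thus compute with weights $1$ for $b$ and $0$ for $c$. For one pair, put $k=\epsilon_a(\nu)$. The screening operator is $b_{(k)}$, and $(\nabla c)_{(j)}=-(j+k)c_{(j-1)}$. The kernel is generated under $\psi_-$ by
\[
\one,\ c_{(-1)}\one\ \ (k>0);\qquad \one\ \ (k=0);\qquad b_{(k)}\one,\ b_{(k)}c_{(-1)}\one\ \ (k<0).
\]
So $K_\nu$ is generated by vectors of weight $\ell(\nu)$, whose true weights differ from $\ell(\nu)$ by a bounded amount. The modes in $\psi_-$ anticommute, and only boundedly many of them have negative true degree. This proves (2).

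For (3), put $\nu=\lambda+\mu$. The associated graded spaces of $K^0,K^1,K^\infty$ are $K_\mu,K_\lambda,K_\nu$. For $j\ge1$, the operators $\Res w^{-j}\psi$ and $\Res(w-1)^{-j}\psi$ lie in the closure of $\psi_-$ at $\infty$. Each is a negative mode at one finite point and does not raise weights at the other. By (1) and induction on the total weight, $K^\infty$ is spanned modulo $\widehat\cF_{>n}+\psi_-K^\infty$ by $Y(K^1_{\le\ell(\lambda)},1)K^0_{\le\ell(\mu)}$. This proves (3) for $n\ge\ell(\nu)$. For smaller $n$ we have $K^\infty\subset\widehat\cF_{>n}$.
\end{proof}

\subsection{Functionals on the $C_2$ algebra}
Let $\bar R$ be the quotient of $R_\bV$ by the ideal generated by the currents and the fields $\psi$. By Lemma~\ref{bar}, the image $\bar R_\nu$ of $\bV_\nu$ is the $E_\nu$-isotypic part of $\bar R$, and $\bar R=\bigoplus_\nu\bar R_\nu$.

Let $\Gamma:\cF\to\bar Z_\nu$ be a linear map such that $\Gamma(f)$ has degree $\wt f-n$ for homogeneous $f$. For $\phi_0\in E_\nu^*$, define a functional $\phi_0\Gamma$ on $B_\nu$ by $x\otimes f\mapsto\phi_0(\Gamma(f)x)$. We call $\Gamma$ \emph{admissible of weight $n$} if every $\phi_0\Gamma$ is the composite of $\Pi$ with a functional on $\bar R_\nu$. By Lemma~\ref{bar}(2) and $H\times H$-equivariance, these functionals span $\bar R_\nu'$. We extend $\Gamma$ linearly over $\bar Z_\nu$. Then $\Gamma\Pi=\Gamma$ and $\Gamma\psi_-\Pi=0$.

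\begin{lemma}\label{adm}
There is a constant $k_0$, independent of $\nu$, such that every admissible $\Gamma$ has the following properties.
\begin{enumerate}
\item $\Gamma(f)=0$ for $\wt f>\ell(\nu)+C$.
\item All values of $\Gamma$ lie in the ideal generated by the $\Gamma(f)$ with $\wt f\ge\ell(\nu)-C$.
\item The latter values lie in the subalgebra of $\bar Z_\nu$ generated in degrees $>-k_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
At the origin of $\Spec\bar Z_\nu$, the operators $\Pi$ and $\psi_-$ become those of $\nabla_\nu$. Their remaining terms have coefficients of negative degree, and so produce vectors of higher weight in $\cF$. Since $\Gamma$ vanishes in weights $>n$, assertions (1) and (2) follow from Lemma~\ref{ferm}(2) by descending induction on $\wt f$.

On $\cD_0$, the polar coefficients of the $s_a$ lie in the closed ideal generated by the nonnegative modes of $\fz$. By Lemma~\ref{theta}, it follows that $\Pi\Theta_i\in\Theta_i+\fz\otimes\cF$. Take $k_0>2C+\max_i\wt v_i$. A mode $(\Pi\Theta_i)_{(j)}$ of degree $k\ge k_0$ has $j\le-2$, so it maps $\bV$ into $C_2(\bV)$.

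Apply this mode to $\Pi(x\otimes f)$ with $\wt f\ge\ell(\nu)-C$. The result is $\Pi(\Theta_{i(j)}x\otimes f)$ plus the value on $x$ of an element of $Z_\nu\widehat\otimes\cF$ of total weight $\wt f+k$. The map $\Gamma$ kills that element by (1). Hence $\phi_0\Gamma(f)\Theta_{i(j)}=0$. Also $\phi_0\Theta_{i(j)}=0$ for weight reasons. So $[\Theta_{i(j)},\Gamma(f)]=0$ in $\bar Z_\nu$, and Lemma~\ref{theta} gives (3).
\end{proof}

For $A=A(\phi_0,E_\lambda,\cD_{\mu,\le e})$, which is a quotient of $\bar Z_\nu$, we will use the identity
\begin{equation}\label{pair}
\tau\bigl(\Gamma(Y(\Pi f,1)\Pi f')\bigr)(h,y)=\phi_0\Gamma\bigl(Y(\Pi(h\otimes f),1)\Pi(y\otimes f')\bigr).
\end{equation}
For homogeneous arguments, only the product ${}_{(k)}$ with $k=\wt f+\wt f'+\wt y-n-1$ contributes to the right side.

\begin{proposition}\label{small}
Each $\bar R_\nu$ is finite-dimensional.
\end{proposition}
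\begin{proof}
Fix $\nu$ and $\lambda$. We first find $n_0$ such that every $\phi_0\Gamma(f)$, with $\Gamma$ admissible, kills $h_{(-k)}\cD$ for $h\in E_\lambda$ and $k>n_0$.

Let $A$ be as above. On $\cD/\fh^L_-\cD$, the ring $Z$ acts through $U(\fh[t])$. For a left current $J$ and $j\ge0$,
\[
J_{(j)}Y(h,1)y=Y(J_{(0)}h,1)y+Y(h,1)J_{(j)}y .
\]
So the vectors $Y(h,1)y$, with $h\in E_\lambda$ and $y\in\cD_{\mu,\le e}$, span a finite-dimensional $\bar Z_\nu$-submodule of the completed quotient. Consequently $A$ is finite-dimensional and $\tau$ is injective on $A$. The $\fh[t]$-module $E_\lambda\otimes\cD_{\mu,\le e}$ is filtered by tensor products of evaluation modules $V_\lambda$ at $1$ and $V_{\mu'}$ at $0$. Only finitely many such products contain $V_\nu$. Hence the closed points of $A$ lie in a finite subset of $\Spec\bar Z_\nu$ which is independent of $\mu$ and $e$.

Apply Lemma~\ref{ferm}(1) at these points, and then Nakayama's lemma. We get $n_1$, independent of $\mu$ and $e$, such that $\Pi(A\otimes\widehat\cF/\widehat\cF_{>\ell(\nu)+C})$ is generated by the $Y(\Pi f,1)\Pi f'$ with $\wt f+\wt f'\le n_1$. If $\Gamma$ has weight $n>e+n_1$, it kills these generators, by \eqref{pair}. So $\Gamma(f)=0$ in $A$ for all $f$. This says that $\phi_0\Gamma(f)$ kills $h_{(-k)}\cD$ for $k>n_1+1-\wt f$. The weights of $\cF$ are bounded below, so $n_0$ exists.

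Now choose a closed embedding $H\subset SL(L)$, and take $n_0$ valid for its matrix coefficients. Let $\mathcal Y\subset JH$ be the scheme of arcs whose matrices are polynomials of degree $<n_0$. It is of finite type. Each $\phi_0\Gamma(f)$ is an $E_\nu$-isotypic functional on $\C[\mathcal Y]$ which kills the images of the negative right currents.

By the formula for the right currents \cite{AG,GMS}, an element $x\in t^{-1}\fh[t^{-1}]$ acts on $\cD/\fh_-^L\cD=\C[JH]$ as a differential operator of order one. Up to sign, its vector field is
\[
g\mapsto(gxg^{-1})_+\,g=gx-(gxg^{-1})_-\,g ,
\]
where $+$ and $-$ denote the regular and polar parts. The second expression shows that it preserves the ideal of $\mathcal Y$. The quotient $H\backslash H[t]$ is open in the affine Grassmannian $H[t^{-1}]\backslash H[t,t^{-1}]$. So these vector fields and those of $H\times H$ span the tangent spaces of the finitely many strata $\mathcal Y\cap H[t^{-1}]t^\kappa H[t^{-1}]$.

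Embed $\mathcal Y$ in an affine space. The ideal of $\mathcal Y$, the operators just described and the isotypic condition define a right $D$-module on it. Its characteristic variety lies in the conormal bundles of the strata, so it is holonomic. Our functionals lie in the dual of its top de Rham cohomology, which is finite-dimensional. Their weights are therefore bounded. By Lemma~\ref{adm}(1), so are the weights of nonzero admissible $\Gamma$. The weight spaces of $\bV_\nu$ are finite-dimensional, and the proposition follows.
\end{proof}

\begin{proposition}\label{large}
Let $\lambda,\mu$ be dominant and aligned. Suppose that $\alpha(\mu)\ge k_0$ for every positive root with $\alpha(\lambda)>0$. Then $\bar R_{\lambda+\mu}\subset\bar R_\lambda\bar R_\mu$.
\end{proposition}
\begin{proof}
Put $\nu=\lambda+\mu$. If the assertion fails, there is an admissible $\Gamma\ne0$, of some weight $n$, such that all $\phi_0\Gamma$ kill $\bar R_\lambda\bar R_\mu$. Choose $\phi_0$ and $h\in E_\lambda$ such that $\phi_0'=\phi_0(h\,\cdot)$ is nonzero on $E_\mu$.

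\emph{Step 1: the ring $A=A(\phi_0,E_\lambda,\cD_{\mu,\le e})$.} Put $u_k'=u_k-\lambda$. Let $\varpi$ be a dominant weight of $G$, and consider the irreducible representation of lowest weight $-\varpi$. In the gauge of Lemma~\ref{bar}(3), its lowest weight line contains a flat section with coordinate
\[
g_\varpi=w^{-\varpi(\nu)}\exp\sum_k\varpi(u_k)w^{-k}/k .
\]
This coordinate is unchanged by $U$-gauge transformations, so it is rational by Lemma~\ref{three}. By (O1), its pole at $1$ has order at most $\varpi(\lambda)$. Modulo nilpotents, its pole at $0$ has order at most $\varpi(\mu)$. Thus
\[
w^{\varpi(\mu)}(w-1)^{\varpi(\lambda)}g_\varpi=\exp\sum_k\varpi(u'_k)w^{-k}/k
\]
is a polynomial in $w^{-1}$ whose nonconstant coefficients are nilpotent. So the $u'_k$ are nilpotent and almost all zero. The ring $A$ is therefore local, and its oper is the canonical form of
\[
\partial_w-p_{-1}-\frac\mu w-\frac\lambda{w-1}-\sum_ku'_kw^{-k-1}.
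\]

Give $u'_k$ order $k$, and let $\mathfrak a^k\subset A$ be spanned by the monomials of order $\ge k$. Expanding at $0$, we see that the modes of degree $-k$ at $0$ equal $M^\mu_k(u')$ modulo $\mathfrak a^{k+1}$. By the invertibility in Lemma~\ref{bar}(3), $\mathfrak a^k$ is also spanned by the monomials of degree $\le-k$ in the modes of negative degree at $0$. Hence, for $y\in\cD_{\mu,e}$, the functional $\tau(\cdot)(h,y)$ kills $\mathfrak a^{e+1}$. For a homogeneous polynomial $\varphi$ of order $e$, we get
\begin{equation}\label{lead}
\tau(\varphi(u'))(h,y)=\phi_0'(\varphi(u)y),
\end{equation}
where on the right $\varphi(u)\in\bar Z_\mu$.

\emph{Step 2: the choice of $e$.} By the hypothesis, $\bar Z_\nu$ and $\bar Z_\mu$ have equally many generators in each degree $-k>-k_0$. So generic linear coordinates $\xi(u_k)$, in this number, are free generators in those degrees for both rings.

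By Lemma~\ref{adm}(3), each $\Gamma(f)$ with $\wt f\ge\ell(\nu)-C$ is a polynomial in these coordinates. Substitute $u_k=u'_k+\lambda$, and let $e$ be the least order of a monomial that occurs for some such $f$. The orders occurring for $f$ are at most $n-\wt f$. Hence $\Gamma$ vanishes in weights $>n-e$. By Lemma~\ref{adm}(2), all its values lie in $\mathfrak a^e$. By \eqref{lead} and Lemma~\ref{bar}(2), there is $y\in\cD_{\mu,e}$ for which
\[
\beta(f)=\tau(\Gamma(f))(h,y)
\]
is a nonzero functional on $\widehat\cF$.

\emph{Step 3.} The same formula on $A\widehat\otimes\cF$ kills $\mathfrak a^1\widehat\otimes\cF$. It thus factors through the closed point of $A$, which is the oper of Lemma~\ref{ferm}(3). At this point $\beta\Pi=\beta$, and $\beta$ kills $\psi_-K^\infty$ and $\widehat\cF_{>n-e}$. By \eqref{pair} and the choice of $\Gamma$, it also kills $Y(K^1_{\le i},1)K^0_{\le j}$ for $i+j\le n-e$. Lemma~\ref{ferm}(3) gives $\beta=0$, a contradiction.
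\end{proof}

\begin{proposition}\label{fg}
The algebras $R_\bV$ and $R_\sV$ are finitely generated.
\end{proposition}
\begin{proof}
Cut the dominant cone by the hyperplanes $\epsilon_a=0$, and choose finitely many generators for the monoid of lattice points of each piece. Write $\nu=\sum n_i\lambda_i$ in the generators of a piece containing it. If some $n_i>k_0$, Proposition~\ref{large} applies to $\lambda_i$ and $\nu-\lambda_i$. So $\bar R$ is generated by finitely many $\bar R_\nu$, and these are finite-dimensional by Proposition~\ref{small}.

The weights of $\bV$ are bounded below, the currents have weight one, and the fields $\psi$ generate a nilpotent ideal. Hence $R_\bV$ is finitely generated. So is $R_\sV$, by Lemma~\ref{DS}.
\end{proof}

\section{The associated variety}\label{s:X}

\subsection{Symbols}
Let $\sigma:B\to\C[T^*H]$ be the map which kills $C_2(B)$ and the fermions. Let $\sigma_\cZ$ be its composite with the restriction to $\cZ$.

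\begin{lemma}\label{div}
Let $x\in\bV$. The coefficient of $t^\mu$ in $\sigma(x)|_{\check T\times\ft}$ is divisible by $\mathbf e_\mu$ in $\C[\ft^{\reg}]$. The same holds for $\sigma_\cZ(x)$.
\end{lemma}
\begin{proof}
Over $\ft^{\reg}$, the universal centralizer is conjugate to $\check T\times\ft^{\reg}$ by a morphism $\ft^{\reg}\to H$. Since $\bV$ is $H\times H$-stable, the first assertion implies the second.

Write $x=S_1\cdots S_dx'$ with $x'\in E\otimes\cF$ and $E\subset\cD_\lambda$. Let $\chi$ be the variable in $\ft^{\reg}$. On the functional which takes the coefficient of $t^\mu$, the modes of $\fz$ satisfy
\[
v_{i(-k)}=0\ \ (k\ge2),\qquad v_{i(-1)}=P_i(\chi),\qquad v_{i(0)}=\partial_\mu P_i(\chi).
\]
Let $A$ be the quotient of $\C[\ft^{\reg}]\otimes Z_E$ by these relations. It is Noetherian, and $\Phi\in\fg\otimes A[w^{-1}]$. Since $\chi$ is regular, some $g\in G(A[[w^{-1}]])$ brings $\nabla$ to the form $\partial_w-\chi-\mu/w$. In the frame $y_a=g\,w^\mu e_a$, the connection is therefore $\partial_w-\epsilon_a(\chi)$.

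Let $M\subset N\otimes A[w^{\pm1}]$ be the module of sections lying in the $A[[w]]$-lattice spanned by the flat sections at $0$. It is projective over $A[w]$. The operator $\nabla$ preserves $M$ and does not increase pole orders at $\infty$. So each element of $M$ is killed by a monic polynomial in $\nabla$. A monic polynomial in $\partial_w$ is injective on $w^{-1}A[[w^{-1}]]=A[[\partial_w]]w^{-1}$. Hence $M\subset\bigoplus_aA[w]y_a$. The same argument for $N^*$ gives equality.

Thus $y_a$ is a Laurent polynomial of degree at most $\epsilon_a(\mu)$, and the sections $e^{\epsilon_a(\chi)w}y_a$ form a basis of flat sections at $0$. In the $a$-th of them, the coefficient of each $w^k$ with $k\ge0$ is divisible by $\epsilon_a(\chi)^{\max(-\epsilon_a(\mu),0)}$. The fermionic vacuum component of $S_1\cdots S_dx'$ involves only these coefficients, one from each section.
\end{proof}

We have $\tl B=B\otimes\cP$, where $\cP$ is the algebra of chiral differential operators on $\C^\times$. It is generated by $\gamma^{\pm1}$ and a current $m$ with $m(z)\gamma(w)\sim\gamma(w)/(z-w)$. The charge is the eigenvalue of $m_{(0)}$. The flat sections for $\tl G$ are $\cE(w)s_a(w)$, where
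\[
\cE(w)=w^{m_{(0)}}\exp\Bigl(-\sum_{k\ne0}m_{(k)}w^{-k}/k\Bigr).
\]
Put $\mathbf C=\tl\bV\cap(B\otimes\C[m,\partial m,\dots])$. Setting $m$ and its derivatives to zero gives a homomorphism $\mathbf C\to\bV$. It is surjective, because $\tl\Pi(x\otimes\one)$ lifts $x$.

\begin{proposition}\label{image}
The images of $\tl\bV$, $\mathbf C$ and $\bV$ under $\sigma_\cZ$ are $\cA(\tl G,N)$, $\cA(\tl G,N)^0$ and $\cA(G,N)$, respectively.
\end{proposition}
\begin{proof}
We work with $\tl G$ and verify the hypotheses of Lemma~\ref{crit}. The divisibility is Lemma~\ref{div}.

Fix $\lambda$, and put $k_a=\max(\epsilon_a(\lambda),0)$, where the $\epsilon_a$ now denote the weights of $\tl G$. Let $f\in\cF$ be the image of $\prod_ac^a_{(-k_a-1)}\one$ under the gauge transformation from $\partial_w-p_{-1}-\lambda/w$ to $\nabla_\lambda$. Let $Q\in\fz_\lambda$ be the vacuum component of $S_1\cdots S_df$. It has degree $\sum_a(k_a-\epsilon_a(\lambda))=\ell(\lambda)$.

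The value of $Q$ at the oper $\nabla_\lambda-1$ is nonzero. Indeed, the gauge transformation preserves vacuum components, and before it the flat sections are triangular with diagonal entries $e^ww^{\epsilon_a(\lambda)}$. So this value is a nonzero multiple of $\prod_a1/(k_a-\epsilon_a(\lambda))!$.

For $h\in\C[\tl\ft]^WE_\lambda$, the element $x=S_1\cdots S_d(h\otimes f)$ has symbol $\sigma(Qh)$. The operator $Q$ induces an equivariant $\C[\tl\fh^*]$-linear endomorphism of $\C[\tl\fh^*]\otimes V_\lambda$. At $\chi\in\tl\ft$, it acts on the highest weight line by a homogeneous polynomial $q(\chi)$ of degree $\ell(\lambda)$. At the central point $m=1$, this is the value just computed, so $q\ne0$. By Lemma~\ref{div}, $\mathbf e_\lambda$ divides $q$. Hence $q$ is a nonzero constant multiple of $\mathbf e_\lambda$.

The exponents of $\sigma_\cZ(x)$ are weights of $V_\lambda$, and its $t^\lambda$-coefficient is $q$ times that of $h$. Lemma~\ref{top} now gives the remaining hypothesis. If $\lambda$ has charge zero, then $x\in\mathbf C$. This proves the first two equalities, and the third follows from (C4).
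\end{proof}

It remains to show that the kernel of $R_\sV\to\cA(G,N)$ is nilpotent. We do this first for $\tl G$.

\subsection{The extended group}
Put $\delta=\det_N(\Phi+m)\in\tl\fz$. As a polynomial in $m$, it is monic of degree $d$.

\begin{lemma}\label{gamma}
\begin{enumerate}
\item We have $\gamma\in\tl\bV$. For $x\in B$, the vector $x\otimes p$ lies in $\tl\bV$ for all $p\in\cP$ of a given weight and sufficiently large charge.
\item For $k\ge1$, there is $\gamma'_k\in\tl\bV\cap(\tl\fz\gamma^{-k}\otimes\cF)$ with $(\gamma'_k)_{(dk-1)}\gamma^k=\pm\one$.
\item A point of $X_{\tl\bV}$ at which $\gamma\ne0$ comes from a point of $X_{\tl B}=T^*\tl H$.
\item On $X_{\tl\bV}$, the function $\delta$ vanishes wherever $\gamma$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On vectors of $\cP$ of weight $e$ and charge $k$, we have $\cE(w)=O(w^{k-e})$.

(2) Normalize the flat sections over $\fz$ by $s_a(0)=e_a$, and put $\gamma'_k=\tl S_1\cdots\tl S_d(c^1\cdots c^d\gamma^{-k})$. Moving $\gamma^k(z)$ past the creation modes of $m$ multiplies each flat section by $(1-w/z)^k$. So the leading term of $\gamma^k(z)\gamma'_k$ is
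\[
\pm z^{-dk}\,b_{1(0)}\cdots b_{d(0)}c^1\cdots c^d=\pm z^{-dk}\one .
\]
Now use skew-symmetry.

(3) Let $\xi$ be the character. By (1), we can extend it to $\tl B$ by $\xi(x)=\xi(\gamma)^{-k}\xi(\gamma_{(-1)}^kx)$ for $k\gg0$. The commutator with $\gamma_{(-1)}$ is nilpotent on each mode $a_{(j)}$, and it lowers the index $j$. Hence
\[
\xi\circ a(z)=\xi(a)\xi+O(z^{-1})
\]
on $\tl B$ for all $a\in\tl\bV$. The same holds for $a=\gamma^{-1}$, since $\gamma_{(-1)}$ is invertible on $\cP$ and $\gamma(z)^{-1}$ expands as a geometric series in $\gamma(z)-\gamma_{(-1)}$. The property is preserved by derivatives and normally ordered products. By (1), $\tl\bV$ and $\gamma^{-1}$ strongly generate $\tl B$. So $\xi$ is a character of $R_{\tl B}$.

(4) The vectors $c^I\gamma$, for subsets $I\subset\{1,\dots,d\}$, lie in $\tl\bV$, and so does $b_1\cdots b_d\gamma^{-1}$. Let $\mathfrak b\subset R_{\tl\bV}$ be the ideal generated by the $c^I\gamma$. Those with $I\ne\emptyset$ have square zero, so $\mathfrak b$ vanishes wherever $\gamma$ does. The ideal contains $b_1\cdots b_d$. It is stable under the derivations $(\tl\nabla c)^a_{(0)}$, which send $c^I\gamma$ to $-c^ac^I\gamma$. Applying all $d$ of them to $b_1\cdots b_d$ gives $\pm\delta$.
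\end{proof}

\begin{proposition}\label{ext}
The reduced ring of $R_{\tl\sV}$ is $\cA(\tl G,N)$.
\end{proposition}
\begin{proof}
Write $V=\tl\sV$. The elements $\gamma$, $\gamma'_k$ and those of $\tl\fz$ commute with the reduced currents, so they define elements of $V$. By Lemma~\ref{gamma}(3), the kernel of $R_V\to\cA(\tl G,N)$ vanishes wherever $\gamma\ne0$. It therefore suffices to show that $\gamma$ does not vanish identically on an irreducible component $X'$ of $X_V$.

Suppose that it does. Then so does $\delta$. Hence some derivative $f=\partial_m^j\delta$ vanishes on $X'$ while $f'=\partial_mf$ does not. Choose $\xi\in X'$, lying on no other component, with $f'(\xi)\ne0$. Put $\mathsf D=f_{(0)}$. The minimal prime of $X'$ is a Poisson ideal containing $f$, so it contains $\mathsf DR_V$. Since $m(w)$ has polar part $k/w$ on $\gamma^k$, we have
\begin{equation}\label{eig}
\mathsf D\gamma^k=\Bigl(kf'_{(-1)}+\sum_{j\ge2}\frac{k^j}{j!}(\partial_m^jf)_{(-j)}\Bigr)\gamma^k .
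\end{equation}

Let $\mathfrak M$ be the span of the operators $a_{(-1)}-\xi(a)$ and $a_{(-j)}$, for $a\in V$ and $j\ge2$. The space $M_n=V/(\mathfrak M^nV+F^nV)$ is finite-dimensional by Proposition~\ref{fg}, and $\mathsf D$ acts on it. Commuting a mode with an element of $\mathfrak M$ lowers its index. So $\xi\circ a_{(n-2)}$ factors through $M_n$ for every $a$. By Lemma~\ref{gamma}(2), $\gamma^k\ne0$ in $M_{dk+1}$. The operator in brackets in \eqref{eig} commutes with $\mathsf D$, and its only eigenvalue on $M_n$ is $kf'(\xi)$. Thus $kf'(\xi)$ is an eigenvalue of $\mathsf D$ on $M_{dk+1}$.

We get a contradiction by showing that the eigenvalues of $\mathsf D$ on $M_n$ are $o(n)$. Let $\widehat R$ be the completion of $R_V$ at $\xi$. Choose topological generators $x_1,\dots,x_s$ of its maximal ideal which are generalized eigenvectors of $\mathsf D$ in every finite quotient. If $x_i$ has a nonzero eigenvalue, it lies in $\mathsf D\widehat R$, and so it is nilpotent by the choice of $\xi$. Then all its derivatives $\partial^jx_i$ are nilpotent in $\widehat R\otimes_{R_V}\gr V$.

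The space $\gr M_n$ is spanned by monomials in the $\partial^jx_i$ having fewer than $n$ derivatives in total. The eigenvalue of a monomial is the sum of the eigenvalues of its factors. For any $J\ge1$, a nonzero monomial has at most $n/J$ factors with $j\ge J$. By nilpotency, the number of its factors with $j<J$ and nonzero eigenvalue is bounded in terms of $J$ alone. This proves the estimate.
\end{proof}

\subsection{Removing the extra factor}

\begin{lemma}\label{torus}
Let $V$ be finitely strongly generated, and graded by weight and by an integer charge. Assume that $F^pV$ vanishes in weight $\Delta$ when $p>2\Delta+C'$, for a constant $C'$. Let $V^0$ be the part of charge zero, and let $\eta$ be a character of $R_{V^0}$, extended by zero to $V$. Suppose that, for any $a^1,\dots,a^l\in V$,
\[
\eta\bigl(a^1_{(-j_1-1)}\cdots a^l_{(-j_l-1)}\one\bigr)=0
\]
for all but finitely many $(j_i)\in\mathbb Z_{\ge0}^l$. Then $\eta$ kills $F^1V$.
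\end{lemma}
\begin{proof}
Fix homogeneous generators of $R_V$. In $\gr V$, every monomial of charge zero is a product of monomials of charge zero and bounded length, which we call short. By descending induction on $p$, the space $V^0\cap F^pV$ is spanned by iterated $(-1)$-products of short monomials with at least $p$ derivatives in total.

Only finitely many short monomials have a nonzero value under $\eta$. If such a monomial has $p$ derivatives and weight $\Delta$, then $p\le2\Delta$, because its powers are nonzero. If $p=0$ for all of them, we are done. Otherwise let $\kappa$ be the largest ratio $p/\Delta$ with $p>0$. Then $\eta$ kills $F^pV$ in weight $\Delta$ whenever $p>\kappa\Delta$.

Define $\bar\eta$ on the part of $\gr V$ of charge zero to be $\eta$ where $p=\kappa\Delta$, and zero elsewhere. It is a ring homomorphism which kills total derivatives. This part is a direct summand of $\gr V$, so $\bar\eta$ extends to a homomorphism from $\gr V$ to a field. Put $\bar a(z)=\sum_j\bar\eta(\partial^ja)z^j/j!$.

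Take a short monomial $\prod_i\partial^{j_i}a^i$ attaining $\kappa$. By hypothesis, $\prod_i\bar a^i(z_i)$ is a nonzero polynomial, so each $\bar a^i(z)$ is a nonzero polynomial. Their product $\prod_i\bar a^i(z)$ is constant, since it has charge zero. Thus each factor is constant. This contradicts $\bar\eta(\partial^{j_i}a^i)\ne0$ for an index with $j_i>0$.
\end{proof}

Embed $\cP$ in the vertex algebra $\mathcal L$ of the even unimodular lattice of signature $(1,1)$, by adjoining $\cE^{\pm1}$ with $\partial\cE=m\cE$. The vertex operator of $\cE$ is $\cE(w)$ times an invertible shift. The fields $\cE b$ and $\cE^{-1}c$ generate another copy $\cF^\sharp$ of $\cF$. Free fermions split off \cite{GS}, so $\cF\otimes\mathcal L=\cF^\sharp\otimes\mathcal K$, where $\mathcal K$ is the commutant. It contains $\cE^{\pm1}$. Up to the shift, the operators $\tl S_a$ are the screening operators of $G$ formed with $\cF^\sharp$. Therefore
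\begin{equation}\label{gauge}
\tl\bV=\text{the part of }\bV\otimes\mathcal K\text{ of degree zero in }\cE,
\end{equation}
and the same holds for $\tl\sV$ and $\sV$.

\begin{proposition}\label{var}
The map $\sigma_\cZ$ identifies the reduced ring of $R_\sV$ with $\cA(G,N)$.
\end{proposition}
\begin{proof}
Let $\xi\in X_\sV$, viewed as a character of $R_\bV$ by Lemma~\ref{DS}. The part of $\cF\otimes\mathcal L$ of charge zero is generated by $b$, $c$, $\gamma^{-1}\partial\gamma$ and $\cE^{\pm1}$. Let $\zeta$ be the character of its $C_2$ algebra which sends $\cE$ to $1$ and $b$, $c$, $\gamma^{-1}\partial\gamma$ to $0$. Extend it by zero and restrict it to $\mathcal K$. Using \eqref{gauge}, put $\eta=\xi\otimes\zeta$ on $\tl\bV$. On $\mathbf C$, this is the composite of $\xi$ with $\mathbf C\to\bV$. In particular $\eta(m)=0$.

The functional $\zeta$ is concentrated in weight zero, and each lattice-homogeneous part of $\mathcal K$ has weights bounded below. So each lattice component of $\zeta$ is smooth. Only finitely many components contribute for given $a^1,\dots,a^l$, and $\xi$ is smooth. This gives the finiteness hypothesis of Lemma~\ref{torus}. The bound on $F^p\tl\bV$ is inherited from $\tl B$. There, only finitely many derivatives $\partial^ja$ of generators have weight $<j/2$, and they are all odd.

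Hence $\eta$ is a character of the part of $R_{\tl\bV}$ of charge zero. It kills the equations of the slices. By Proposition~\ref{ext}, it factors through $\cA(\tl G,N)^0/(m)=\cA(G,N)$. So $\xi(x)$ depends only on $\sigma_\cZ(x)$, for every $x\in\bV$. The kernel of $R_\sV\to\cA(G,N)$ thus vanishes on $X_\sV$, and it is nilpotent by Proposition~\ref{fg}. The map is surjective by Proposition~\ref{image}.
\end{proof}

\section{Simplicity and the main theorem}\label{s:main}

\begin{proposition}\label{simple}
The vertex algebra $\sV$ is simple.
\end{proposition}
\begin{proof}
First let $I$ be a nonzero ideal of $\tl\sV$. As in the proof of Lemma~\ref{gamma}(3), the space $\bigcup_k\gamma_{(-1)}^{-k}I$ is stable under the modes of $\tl\sV$ and of $\gamma^{-1}$. These fields generate the simple algebra $\mathbf I\otimes\cF\otimes\cP$. So $\gamma^k\in I$ for some $k$, and $\one\in I$ by Lemma~\ref{gamma}(2).

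Next let $I\subset\sV$ be a nonzero ideal which is graded by fermion number. By \eqref{gauge}, $(I\otimes\mathcal K)\cap\tl\sV$ is a nonzero ideal of $\tl\sV$. Hence $I=\sV$.

In an arbitrary nonzero ideal, take a nonzero $x$ with the fewest components for the fermion number. By the graded case, after applying modes we may assume that one component is $\one$. Then $\partial x$ has fewer components, so $\partial x=0$. Thus $x$ is central in the simple algebra $\mathbf I\otimes\cF$, and $x=\one$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a connected reductive complex group, and let $N$ be a finite-dimensional representation. Then $\sV(G,N)$ is a simple, conformal, finitely strongly generated vertex superalgebra, and
\[
X_{\sV(G,N)}\simeq\mathcal M_C(G,N)
\]
as graded Poisson varieties. In particular, $\sV(G,N)$ is quasi-lisse.
\end{theorem}
\begin{proof}
Combine Propositions~\ref{conf}, \ref{fg}, \ref{var} and~\ref{simple}. The isomorphism is induced by the inclusion $\sV\subset\mathbf I\otimes\cF$. It therefore respects the gradings and the Poisson brackets, by (C1). Finally, $\mathcal M_C(G,N)$ has symplectic singularities \cite{Be}, and so it has finitely many symplectic leaves \cite{Ka}.
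\end{proof}

The identifications of Coulomb branches in \cite[Section 4]{BFN1} and \cite{BFN2} give the following.

\begin{corollary}
Every affine hypertoric variety, unimodular or not, and every generalized slice $\overline{\mathcal W}{}^\lambda_\mu$ in an affine Grassmannian of type ADE, is the associated variety of a simple conformal quasi-lisse vertex superalgebra.
\end{corollary}

\end{document}
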